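\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\D}{\mathcal D}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\arcosh}{arcosh}

\begin{document}
\title{Entire solutions of subcubic growth of the equation $\sigma_2(D^2u)=1$
in $\R^3$ and special Lagrangian graphs of critical phase}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
It is proved that an entire solution of $\sigma_2(D^2u)=1$ in $\R^3$ which is
$O(|x|^\gamma)$ for some $\gamma<3$ is a quadratic polynomial. No convexity is
assumed. This extends the Liouville theorem of Warren and Yuan from quadratic
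growth to every order of growth below three. We also show that polynomial growth
of any order forces Euclidean volume growth of the gradient graph, and that
homogeneous solutions of $\sigma_2(D^2v)=0$ without critical points have no
degrees strictly between $2$ and $(7+\sqrt{33})/4$.
\end{abstract}

\section{Introduction}

The equation
\begin{equation}\label{E:main}
\sigma_2(D^2u)=\lambda_1\lambda_2+\lambda_2\lambda_3+\lambda_3\lambda_1=1,
\end{equation}
where $\lambda_i$ are the eigenvalues of the Hessian of a function $u$ in $\R^3$,
stands between the Laplace and Monge--Amp\`ere equations. It is also the special
Lagrangian equation $\sum\arctan\lambda_i=\pm\pi/2$ with the critical phase.

For larger phases, every entire solution is a quadratic polynomial \cite{Y2}. For
the critical phase this is false: Warren \cite{W} found the solution
$(x_1^2+x_2^2-1)e^{x_3}+\frac14e^{-x_3}$. On the other hand, Warren and Yuan
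\cite{WY} proved that entire solutions of (\ref{E:main}) of quadratic growth are
quadratic polynomials. These two results leave the question of how slowly a
non-quadratic solution can grow.

An entire harmonic function which is not a polynomial of degree at most two grows
at least cubically. In this article we prove that the order of growth of a
non-quadratic entire solution of (\ref{E:main}) is also at least three. We know of
no published Liouville theorem for (\ref{E:main}) which allows growth $|x|^\gamma$
with $\gamma>2$ and imposes no convexity condition or additional one-sided bound.

The difficulty is that the Hessian estimate of \cite{WY} is exponential in
$\sup|\nabla u|/r$, so that uniform ellipticity is lost as soon as the growth is
faster than quadratic. The rescaled solutions then approach the degenerate
equation $\sigma_2=0$, which is satisfied, for instance, by every function of one
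variable.

\section{Content}
\begin{itemize}\itemsep0pt
\item[] \ref{S:results}. Main results
\item[] \ref{S:back}. Background
\item[] \ref{S:strategy}. The strategy of the proof
\item[] \ref{S:prelim}. Preliminary observations
\item[] \ref{S:volume}. Volume growth. Proof of Theorem \ref{T:volume}
\item[] \ref{S:freq}. Frequency and asymptotic homogeneity
\item[] \ref{S:hom}. Homogeneous solutions. Proof of Theorem \ref{T:hom}
\item[] \ref{S:scale}. Rescaling. The nondegenerate case
\item[] \ref{S:deg}. The degenerate case. End of the proof of Theorem \ref{T:main}
\item[] \ref{S:concl}. Concluding remarks
\end{itemize}

\section{Main results}\label{S:results}

\subsection{Hessian equation version}

\begin{Theorem}\label{T:main}
Let $u$ be a smooth solution of (\ref{E:main}) in $\R^3$. If
\begin{equation}\label{E:growth}
|u(x)|\le C(1+|x|)^\gamma
\end{equation}
for some $\gamma<3$, then $u$ is a quadratic polynomial.
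\end{Theorem}

We use the norm $|H|^2=\tr H^2$ for symmetric matrices, so that
$2\sigma_2(H)=(\tr H)^2-|H|^2$. The branch of the equation $\sigma_2(D^2v)=0$ on
which $\Delta v\ge0$ is the degenerate elliptic equation
\begin{equation}\label{E:deg}
\Delta v=|D^2v|.
\end{equation}
We call $x$ a {\bf critical point} of a continuous function $v$ if some smooth
function with zero gradient at $x$ touches $v$ from below at $x$.

\begin{Theorem}\label{T:hom}
Let $v$ be a continuous viscosity solution of (\ref{E:deg}) in
$\R^3\setminus\{0\}$, positively homogeneous of degree $d\ge2$ and without critical
points. Then $v$ is real analytic, and either $v$ is a nondegenerate quadratic
form or
$$d\ge\frac{7+\sqrt{33}}4=3.186\ldots$$
\end{Theorem}

\subsection{Minimal graph version}

The gradient graph $\Gamma=\{(x,\nabla u(x))\}\subset\R^6$ of a solution of
(\ref{E:main}) is special Lagrangian. Theorem \ref{T:main} says that $\Gamma$ is a
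plane if it lies in a region $\{(x,y):|y|\le C(1+|x|)^p\}$ with $p<2$. One
ingredient holds for all $p$. Denote by $\Gamma_\rho$ the part of $\Gamma$ in the
ball of radius $\rho$ about $0\in\R^6$.

\begin{Theorem}\label{T:volume}
If an entire solution of (\ref{E:main}) satisfies (\ref{E:growth}) with some
$\gamma<\infty$, then $\operatorname{Vol}(\Gamma_\rho)=O(\rho^3)$ as $\rho\to\infty$.
\end{Theorem}

\section{Background}\label{S:back}

The closest earlier result is the case $\gamma=2$ of Theorem \ref{T:main}
\cite{WY}. Other Liouville theorems use convexity in place of a growth bound. Yuan
\cite{Y1} treated convex solutions of special Lagrangian equations. Chang and Yuan
\cite{CY} and Shankar and Yuan \cite{SY} treated almost convex and semiconvex
solutions of $\sigma_2=1$, respectively, in all dimensions.

We will use the following known facts.

\medskip\noindent
{\bf A. Gradient estimate} \cite{T}, \cite{CW}. If $\sigma_2(D^2u)=\e^2>0$ in the
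ball $B(x,r)$, then $|\nabla u(x)|\le C(r^{-1}\sup_{B(x,r)}|u|+\e r)$.

\medskip\noindent
{\bf B. Hessian estimate} \cite{WY}. Solutions of (\ref{E:main}) satisfy
$$|D^2u(x)|\le C\exp\big(Cr^{-3}\sup\nolimits_{B(x,r)}|\nabla u|^3\big).$$
Hence an entire solution with $\sup_{B(0,r_k)}|\nabla u|=O(r_k)$ along some
sequence $r_k\to\infty$ has bounded Hessian. It is then quadratic, by the
Evans--Krylov estimate.

\medskip\noindent
{\bf C. Minimal submanifolds} \cite{HL}, \cite{Si}, \cite{M}. The graph $\Gamma$ is
area minimizing. A nonnegative subharmonic function $f$ on $\Gamma$ satisfies the
mean value inequality $\sup_{\Gamma_\rho}f\le C\rho^{-3}\int_{\Gamma_{2\rho}}f$. Put
$\Theta=\lim_{\rho\to\infty}\operatorname{Vol}(\Gamma_\rho)/(\frac43\pi\rho^3)$. Then
$\Theta\ge1$, with equality only for a plane. If $\Theta<\infty$ and
$\rho_k\to\infty$, a subsequence of $\rho_k^{-1}\Gamma$ converges to a special
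Lagrangian cone, an area minimizing integral current of density $\Theta$.
Two-dimensional area minimizing cones are sums of planes with integer
multiplicities.

\medskip\noindent
{\bf D. Small perturbations} \cite{Sa}. Let $G$ be a degenerate elliptic function
of symmetric matrices, $G(0)=0$, which is $C^2$ and uniformly elliptic near $0$. If
$G(D^2w)=0$ in $B(0,1)$ and $\sup|w|$ is small, then $|D^2w(0)|$ is small. The
estimate depends on $G$ only through its $C^2$ norm and ellipticity constants in a
given neighborhood of $0$.

\medskip\noindent
{\bf E. Minkowski's inequality} \cite{Sch}. If $k$ is the support function of a
smooth convex body in $\R^3$, then the mixed volumes satisfy
$\mathcal V(g,1,k)^2\ge\mathcal V(g,g,k)\mathcal V(1,1,k)$ for all
$g\in C^\infty(S^2)$.

\medskip\noindent
{\bf F. Hersch's lemma} \cite{He}. An absolutely continuous finite measure on $S^2$
is taken by some conformal automorphism to a measure with center of mass $0$.

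\section{The strategy of the proof}\label{S:strategy}

{\bf Step 1.} The level surfaces of $u$ are mean convex. This gives a scale
invariant integral inequality, from which we deduce Theorem \ref{T:volume}.

{\bf Step 2.} The coordinates $x_i$ are harmonic on $\Gamma$. We show that their
frequency, in the sense of Almgren \cite{A} and with the Gaussian weight of Poon
\cite{P}, has a limit $\alpha$. The assumption $\gamma<3$ gives $\alpha>1/2$.

{\bf Step 3.} If suitable rescalings of $u$ stay bounded, they converge to a
homogeneous solution of degree $1+1/\alpha<3$. Its Legendre transform is harmonic
on a branched covering. Minkowski's inequality identifies $\alpha(\alpha+1)$ as
the first eigenvalue of that covering, and Hersch's argument \cite{He} bounds the
number of sheets. A discrete counterpart of this use of mixed volumes appears in
\cite{I}.

{\bf Step 4.} If the rescalings are unbounded, we find a plane along which they
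stay bounded. The catenoid barriers of Hoffman and Meeks \cite{HM} show that the
renormalized limit depends on one variable. A flux computation then gives
$\Theta<2$ and shows that $\Theta$ is an integer.

\section{Preliminary observations}\label{S:prelim}

Let $u$ be smooth, with $\sigma_2(D^2u)=\e^2$, $\e\ge0$, and $\Delta u\ge0$. Denote
$$y=\nabla u,\quad H=D^2u,\quad \sigma=\Delta u,\quad T=\sigma I-H,\quad
V=\det T,\quad T[a]=Ta\cdot a,$$
$$N=(\e^2|x|^2+|y|^2)^{1/2},\quad F=T(\e^2x+Hy),\quad q=\e^2T[x]+T[y],\quad
\eta=y-Hx.$$
Integrals are taken with respect to $dx$, except for integrals over subsets of
$\Gamma$, which are taken with respect to its volume.

\begin{Lemma}\label{L:alg}
We have $|H|\le\sigma$, $0\le T\le\frac43\sigma I$, and the rows of $T$ are
divergence free. Moreover,
\begin{gather}
\cof H=\e^2I-HT,\qquad(\e^2I+H^2)T=VI,\qquad V=\e^2\sigma-\det H,\label{E:alg}\\
|H-\sigma\,n\otimes n|^2=2\sigma T[n]-2\e^2\quad\text{if }|n|=1,\label{E:rank}\\
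|\e^2Ta+THb|^2\le V(\e^2T[a]+T[b]),\qquad|TH|^2\le C\sigma V,\qquad
\dv F=3V.\label{E:CS}
\end{gather}
\end{Lemma}

\begin{proof}
The equation reads $|H|^2=\sigma^2-2\e^2$. This gives $|H|\le\sigma$, $T\ge0$ and
(\ref{E:rank}). Each eigenvalue satisfies
$\lambda^2+\frac12(\sigma-\lambda)^2\le\sigma^2$, so that $\lambda\ge-\sigma/3$. The
identities (\ref{E:alg}) are checked in an eigenbasis, using
$(\lambda_1+\lambda_2)(\lambda_1+\lambda_3)=\lambda_1^2+\e^2$. For a unit vector $n$
we have $\e^2T[n]+T[Hn]=V$, so the first inequality in (\ref{E:CS}) is the
Cauchy--Schwarz inequality. The second follows from $(TH)^2\le VT$. Finally,
$\dv T=0$ for any function $u$, and differentiating the equation gives
$\dv(T\nabla y_i)=0$. Thus $\dv F=\e^2\tr T+\tr HTH=3V$.
\end{proof}

For $s>0$ the Lipschitz field $n_s=y/\max(|y|,s)$ satisfies, almost everywhere,
\begin{equation}\label{E:divn}
\dv n_s=\frac\sigma s\,{\bf 1}_{|y|<s}+\frac{T[y]}{|y|^3}\,{\bf 1}_{|y|\ge s}.
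\end{equation}
Since $|n_s|\le1$, we obtain the {\bf perimeter inequality}: for every compactly
supported Lipschitz function $\varphi\ge0$,
\begin{equation}\label{E:per}
\frac1s\int_{|y|<s}\varphi\sigma+\int_{|y|\ge s}\varphi\,\frac{T[y]}{|y|^3}
\le\int|\nabla\varphi|.
\end{equation}
In particular, the two integrals with $\varphi=1$, taken over a ball of radius $r$,
are at most $Cr^2$ for all $s$.

Now let $u$ solve (\ref{E:main}), so that $\e=1$. Since $\Delta u\ne0$, we may
assume $\sigma>0$; then $\sigma>1$. We also assume $u(0)=0$, $\nabla u(0)=0$ and
$\gamma\ge2$. By Fact A,
\begin{equation}\label{E:p}
N\le C(1+|x|)^p,\qquad p=\gamma-1.
\end{equation}

The metric of $\Gamma$ is $I+H^2$. By (\ref{E:alg}), its volume element is $V\,dx$
and its Laplacian is $V^{-1}L$, where $Lf=\dv(T\nabla f)=\tr(TD^2f)$. Also,
$2\sigma=\tr T\le3V$. The position vector $Z=(x,y)$ has length $N$. The derivative
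along its tangential part is $V^{-1}F\cdot\nabla$, and its normal part satisfies
$V|Z^\perp|^2=T[\eta]$.

For $0<\rho_0<\rho$ put $\xi=(\max(N,\rho_0)^{-3}-\rho^{-3})_+$. Integrating
$\dv(f\xi F)$ gives the monotonicity identity
\begin{equation}\label{E:mono}
\rho^{-3}\int_{\Gamma_\rho}f=\rho_0^{-3}\int_{\Gamma_{\rho_0}}f
+\int_{\Gamma_\rho\setminus\Gamma_{\rho_0}}f\,\frac{|Z^\perp|^2}{N^5}
+\frac13\int\xi\,F\cdot\nabla f
\end{equation}
for locally Lipschitz $f$.

\section{Volume growth. Proof of Theorem \ref{T:volume}}\label{S:volume}

We claim that
\begin{equation}\label{E:ann}
\int_{r\le|x|\le2r}\frac q{N^3}\le Cr^2.
\end{equation}
Where $|y|<r$, the integrand is at most $C\sigma/r$, and (\ref{E:per}) applies.
Where $|y|\ge r$, the term $T[y]/N^3$ is again controlled by (\ref{E:per}). The
integral of $T[x]/N^3$ over $2^jr\le|y|<2^{j+1}r$ is at most $C4^{-j}r^2$. This
proves (\ref{E:ann}).

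For large $r$, let $\varphi=1$ for $|x|\le r$, let $\varphi=2-\log|x|/\log r$ for
$r\le|x|\le r^2$, and let $\varphi=0$ elsewhere. By (\ref{E:ann}),
$\int|\nabla\varphi|^2qN^{-3}\le C/\log r$. The number
$$K=\sup_{\rho\ge1}\rho^{-3}\int_{\Gamma_\rho}\varphi^2$$
is finite. By (\ref{E:p}), $N\le Cr^{2p}$ on the support of $\varphi$. Summing over
dyadic ranges of $N$, we get $\int_{N\ge1}\varphi^2VN^{-3}\le CK\log r$.

Apply (\ref{E:mono}) with $f=\varphi^2$ and $\rho\to\infty$. Since $|F|^2\le Vq$,
$$K\le\int\varphi|\nabla\varphi|\frac{\sqrt{Vq}}{N^3}
\le(CK\log r)^{1/2}\Big(\frac C{\log r}\Big)^{1/2}.$$
Thus $K$ is bounded independently of $r$. Letting $r\to\infty$ proves Theorem
\ref{T:volume}. \qed

\medskip
Taking $f=1$ in (\ref{E:mono}), we find
$4\pi\Theta=4\pi+3\int_\Gamma|Z^\perp|^2N^{-5}<\infty$. If $\varphi\in C_c^\infty(\R^3)$
equals $1$ near $0$, then (\ref{E:mono}) with $f=\varphi(x/r)$, $\rho_0\to0$ and
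$\rho\to\infty$ gives
\begin{equation}\label{E:flux}
4\pi\Theta=-\lim_{r\to\infty}\int\frac{F\cdot\nabla(\varphi(x/r))}{N^3}.
\end{equation}

\section{Frequency and asymptotic homogeneity}\label{S:freq}

Denote $G_\rho=\rho^{-3}e^{-N^2/2\rho^2}$ and $\av f=\av f_\rho=\int fG_\rho$. Put
$$P(\rho)=\av{V|x|^2},\qquad R(\rho)=\sqrt{P(\rho)}.$$
By the mean value inequality and Theorem \ref{T:volume},
\begin{equation}\label{E:sup}
\sup_{\Gamma_\rho}|x|\le CR(\rho),\qquad R(\rho)\le C\rho.
\end{equation}
For a number $\alpha$, define
$$w=(1+\alpha)u-\alpha\,x\cdot y,\qquad
\D=\e^2(1-\alpha)^2T[x]+T[y-\alpha Hx].$$
Notice that $\nabla w=y-\alpha Hx$ and $\D=q-2\alpha\,x\cdot F+\alpha^2V|x|^2$. In this
section $\e=1$.

\begin{Proposition}\label{P:freq}
The function $R$ is increasing, and there is $\alpha\in[1/p,1]$ such that, as
$\rho\to\infty$,
\begin{enumerate}
\item $R(s\rho)/R(\rho)\to s^\alpha$ for each $s>0$, and $R(s\rho)\le s^2R(\rho)$ for
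all $s\ge1$ once $\rho$ is large;
\item $\int_{N<\rho}\D=o(\rho^3R^2)$;
\item $\av{Vx}=o(R)$;
\item $\sup_{\Gamma_\rho}|w|=o(\rho R)$.
\end{enumerate}
\end{Proposition}

\subsection{Differential identities}

A prime stands for $\rho\,d/d\rho$. Let $Q=2\rho^2\av\sigma$ and $S=\av q$. We have
$G_\rho'=(N^2/\rho^2-3)G_\rho$ and $\nabla G_\rho=-\rho^{-2}(x+Hy)G_\rho$. Integrating
the divergences of $G_\rho Tx$ and $G_\rho y$ gives
$$Q=\av{x\cdot F}=2\av{x\cdot y+Hy\cdot y}.$$
Integrating the divergence of $G_\rho fF$ gives
\begin{equation}\label{E:der}
\av{Vf}'=\av{F\cdot\nabla f}+\rho^{-2}\av{fT[\eta]}.
\end{equation}
Consequently,
$$P'=2Q+\rho^{-2}\av{|x|^2T[\eta]}>0,\qquad
Q'=-Q+2\av{\sigma N^2}=2S-2\av{x\cdot\eta}.$$
Also, $Q^2\le PS$ by (\ref{E:CS}).

Introduce the frequency $\beta=Q/P$ and the error
$\delta=\rho^{-1}\av{T[\eta]}_{2\rho}^{1/2}$. Since $|Z^\perp|^2N^{-5}$ is integrable on
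$\Gamma$, we have $\delta\to0$ by dominated convergence.

We say that $\rho$ is a {\bf doubling radius} if $P(s\rho)\le s^4P(\rho)$ for all
$s\ge1$. At such a radius, (\ref{E:sup}) gives $|x|^2\le CP(1+N/\rho)^4$ everywhere.
Moreover, $2Q(3\rho)\le P'(3\rho)\le CP(6\rho)\le CP(\rho)$, and similarly $\beta\le C$.
Powers of $N/\rho$ are absorbed by widening the Gaussian. Hence
$$\av{|x|^2T[\eta]}\le CP\rho^2\delta^2,\qquad
\av{\sigma|x|^2}\le\frac{CP^2}{\rho^2},\qquad
\delta^2\le\frac C{\rho^2}\av{\sigma|y|^2+V|x|^2}_{2\rho}\le\frac{CP}{\rho^2}.$$
By (\ref{E:rank}), $|\eta|^2\le\sigma T[\eta]$, and therefore
$|\av{x\cdot\eta}|\le CP\delta$. Thus, at doubling radii,
\begin{equation}\label{E:ode}
\beta'=\frac{2(PS-Q^2)}{P^2}+O(\delta),\qquad
\Big(\log\frac R\rho\Big)'=\beta-1+O(\delta^2),\qquad\delta\le C\frac R\rho\le C.
\end{equation}

\subsection{Proof of Proposition \ref{P:freq}}

Fix $\beta_1<\beta_2$ with $1\notin[\beta_1,\beta_2]$. We claim that $\beta$ cannot
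descend from $\beta_2$ to $\beta_1$ along an interval of sufficiently large doubling
radii. We may assume $\beta\in[\beta_1,\beta_2]$ on that interval. Then
$(\log(R/\rho))'$ has a fixed sign and is bounded away from $0$. As $R/\rho$ is
bounded, $\int(R/\rho)^{1/2}d\rho/\rho\le C$ there. Hence
$\int\delta\,d\rho/\rho\le C\sup\delta^{1/2}$, which tends to $0$. Since
$\beta'\ge-C\delta$, the claim follows.

Since $P\le C\rho^2$, there are arbitrarily large $\rho_1$ with
$P(s\rho_1)\le s^{5/2}P(\rho_1)$ for all $s\ge1$. For them, $\beta(\rho_1)\le5/4$. Fix a
large $\rho_0$, and let $[\rho_*,\rho_1]$ be the maximal subinterval of
$[\rho_0,\rho_1]$ on which $P'\le4P$. It consists of doubling radii. By the claim,
$\beta\le3/2$ on it, and so $P'<4P$ on it by (\ref{E:ode}). Therefore $\rho_*=\rho_0$,
and all large radii are doubling.

The claim now shows that $\beta$ has a limit $\alpha$, and $R'/R\to\alpha$. By
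(\ref{E:sup}) and (\ref{E:p}), $c\rho^{1/p}\le R\le C\rho$. Thus $1/p\le\alpha\le1$, and
statement 1 is proved.

By (\ref{E:ode}), the integral of $(PS-Q^2)/P^2$ against $d\rho/\rho$ over
$[\rho,2\rho]$ tends to $0$. Since $\av\D/P=(PS-Q^2)/P^2+(\beta-\alpha)^2$, statement 2
follows.

We have $\av F=-\rho^2\int T\nabla G_\rho=0$. So (\ref{E:der}) gives
$\av{Vx}'=O(R\delta^2)=o(R')$, which implies statement 3.

To prove statement 4, put $\omega(\rho)=\sup_{\Gamma_\rho}|w|$. Since $Lw=2(1-\alpha)$
and $L|x|^2=4\sigma$, the function $|w|+(1-\alpha)|x|^2$ is subharmonic on $\Gamma$.
Also, $(1-\alpha)R^2=o(\rho R)$. Hence
$$\omega(\rho/2)\le C\rho^{-3}\int_{\Gamma_\rho}|w|+o(\rho R).$$
Apply (\ref{E:mono}) with $f=|w|$. We have $|F\cdot\nabla w|^2\le VN^2\D$. By statement
2 and dyadic summation, the last term in (\ref{E:mono}) is $o(\rho R)$. It follows
that
$$\omega(\rho/2)\le\theta\,\omega(\rho)+o(\rho R),\qquad
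\theta=C\int_{\Gamma\setminus\Gamma_{\rho_0}}\frac{|Z^\perp|^2}{N^5}.$$
Choose $\rho_0$ so that $\theta<2^{-\gamma-3}$. Since $\omega=O(\rho^\gamma)$ and
$R(2\rho)\le4R(\rho)$, iteration gives $\omega=o(\rho R)$. \qed

\section{Homogeneous solutions. Proof of Theorem \ref{T:hom}}\label{S:hom}

\subsection{Regularity}

Write $v=|x|^df$, where $f$ is a function on $S^2$, and put $W=\nabla^2f+d^2fI$. For
smooth $f$, at points of $S^2$, the Hessian of $v$ has radial entry $d(d-1)f$, mixed
entries $(d-1)\nabla f$ and tangential block $\nabla^2f+d\,fI$. Hence
\begin{equation}\label{E:link}
\sigma_2(D^2v)=\det W-(d-1)^2(d^2f^2+|\nabla f|^2),
\end{equation}
and the tangential block of $T$ is $\cof W$. The inequality $\Delta v\ge|D^2v|$ holds
if and only if $W\ge0$ and (\ref{E:link}) is nonnegative. The same is true with
strict inequalities.

Use a gnomonic chart $z\in\R^2$ centered at any given point of $S^2$, and let $g(z)$
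be the matrix of the round metric. For $\phi=\sqrt{1+|z|^2}\,f$, the tensor
$\sqrt{1+|z|^2}\,W$ has the matrix $D^2\phi+A$, where $A=(d^2-1)\phi\,g$. Testing $v$
with homogeneous functions, we find that, in the viscosity sense,
$$D^2\phi+A\ge0,\qquad\det(D^2\phi+A)=K(z,\phi,\nabla\phi).$$
Here $K$ is real analytic, and it is positive unless $\phi$ and $\nabla\phi$ both
vanish. In particular, $\phi$ is semiconvex. As $v$ has no critical points, there is
$c>0$ such that $K\ge4c^2$ on the graph of the subdifferential of $\phi$ near $0$.

We now use a Legendre transform, in the manner of Lewy (compare \cite{CY}). Choose a
disc $U$ about $0$ on which $|A-A(0)|\le c/2$, and put
$$\Phi=\phi+\tfrac12z\cdot(A(0)+cI)z,\qquad E=cI+A(0)-A.$$
Then $\frac c2I\le E\le\frac{3c}2I$, $D^2\Phi\ge E$ and $\det(D^2\Phi-E)=K$. The Legendre
transform $\psi(\zeta)$ of $\Phi|_{\overline U}$ is $C^{1,1}$. The set
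$U^*=(\nabla\psi)^{-1}(U)$ is open. It is connected, because $\nabla\psi:U^*\to U$ is a
proper surjection with convex fibers. Through $z=\nabla\psi$, $\Phi=\zeta\cdot z-\psi$ and
$\nabla\Phi=\zeta$, we regard $E$ and $K$ as analytic functions of
$(\zeta,\psi,\nabla\psi)$.

We claim that $B=D^2\psi$ satisfies
\begin{equation}\label{E:leg}
\tr(EB)+(K-\det E)\det B=1
\end{equation}
wherever it exists in $U^*$. If $B>0$, then $\Phi$ has Hessian $B^{-1}$ at $z$, and
(\ref{E:leg}) is the equation $\det(B^{-1}-E)=K$. In general, for $t>0$ a paraboloid
with gradient $\zeta$ and Hessian $(B+tI)^{-1}$ touches $\Phi$ from below at $z$. Hence
$(B+tI)^{-1}-E$ cannot be positive definite with determinant greater than $K$.
Letting $t\to0$ excludes $B=0$, and gives $\tr EB\ge1$ if $B$ has rank one. But
$D^2\Phi\ge E$ implies $B\le E^{-1}$, so $\tr EB\le1$ for $B$ of rank one. This proves
(\ref{E:leg}).

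Since $K-\det E>0$ and $B\ge0$ is bounded, (\ref{E:leg}) is uniformly elliptic. The
difference quotients of $\psi$ solve linear uniformly elliptic equations in two
variables, with bounded coefficients and bounded right hand sides. By Nirenberg's
estimate \cite{N}, their gradients are uniformly H\"older continuous. So $D^2\psi$ is
H\"older continuous, and $\psi$ is real analytic.

Suppose that $Be=0$ at a point $\zeta_0$ for some unit vector $e$, and let
$h=\partial_e\psi=e\cdot z$. The matrix $E$ is a function of $(z,\phi)$, and
$\partial_ez=\nabla h$, $\partial_e\phi=\nabla\phi\cdot\nabla h$. Also,
$\det B\le C|\nabla h|$. Differentiating (\ref{E:leg}) therefore gives
$|a^{ij}h_{ij}|\le C|\nabla h|$, with $(a^{ij})$ positive definite.

The function $h$ is not constant on $U^*$, since $\nabla\psi(U^*)=U$. Let $h_m$ be the
leading Taylor term of $h-h(\zeta_0)$. It has degree $m\ge2$ and solves
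$a^{ij}(\zeta_0)\partial_{ij}h_m=0$. Convexity of $\psi$ gives $\partial_eh_m\ge0$, so
$\partial_eh_m=0$ by the maximum principle. Then $h_m$ is a solution of degree $m\ge2$
depending on one variable, which is impossible. Thus $B>0$, and $v$ is real
analytic.

\subsection{The branched covering}

We apply the notation of Section \ref{S:prelim} to $v$, with $\e=0$. Then
$$Hx=(d-1)y\ne0,\qquad V=-\det H\ge0,\qquad(\cof H)^2=VT.$$
By (\ref{E:link}), $W>0$, so $T$ is positive definite on $x^\perp$.

The surface $\Sigma=\{|y|=1\}$ is a radial graph over $S^2$. Let $X:\Sigma\to\R^3$ be
the inclusion and $n=y|_\Sigma:\Sigma\to S^2$. If $\tau$ is tangent to $\Sigma$, then
$H\tau\perp y$, and therefore
$$|dn(\tau)|^2=\frac{|H\tau\times Hx|^2}{(d-1)^2}=V\,\frac{T[\tau\times x]}{(d-1)^2}.$$
The last fraction defines an analytic Riemannian metric on $\Sigma$, with area
element $dA$. The analytic map $n$ is weakly conformal for this metric. It is not
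constant: otherwise $v$ would depend on one variable and $\nabla v$ would vanish on a
plane. So $n$ is a holomorphic or antiholomorphic branched covering with $m\ge1$
sheets, and $\int_\Sigma V\,dA=4\pi m$.

Where $V\neq0$, the local Legendre transform of $v$ is harmonic, because
$\tr H^{-1}=\sigma_2(H)/\det H=0$. Its gradient $x(y)$ is harmonic and homogeneous of
degree $\alpha=1/(d-1)$. Hence
\begin{equation}\label{E:eig}
\Delta_\Sigma X+\lambda VX=0,\qquad\lambda=\alpha(\alpha+1)\in(0,2].
\end{equation}
By continuity, this holds on all of $\Sigma$.

\begin{Lemma}\label{L:index}
The form $\mathcal Q(f)=\int_\Sigma(|\nabla f|^2-\lambda Vf^2)\,dA$ is nonnegative on
functions with $\int_\Sigma fV\,dA=0$.
\end{Lemma}

\begin{proof}
Identify $\Sigma$ with $S^2$ by $\vartheta=X/|X|$, and write $f=|X|g$. After an
integration by parts,
$$\mathcal Q(f)=\int_{S^2}(a\nabla g\cdot\nabla g-bg^2),$$
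with a smooth positive definite symmetric tensor $a$ and a smooth function $b$. By
(\ref{E:eig}), the operator $\dv(a\nabla g)+bg$ annihilates the three coordinates
$\vartheta_i$. Since $\nabla^2\vartheta_i=-\vartheta_iI$, this means that $\dv a=0$ and
$b=\tr a$.

The condition $\dv a=0$ says that $\cof a$, viewed as a $1$-form with values in
$\R^3$, is closed. Its primitive parametrizes a closed convex surface with normal
$\vartheta$, whose support function $k$ satisfies $\nabla^2k+kI=\cof a$. Therefore
$$\mathcal Q(f)=-\int_{S^2}g\,\tr\big(a(\nabla^2g+gI)\big)=-6\,\mathcal V(g,g,k).$$
By Fact E, $\mathcal Q$ is nonnegative on a hyperplane. Since $\mathcal Q(1)<0$, it is
nonnegative on the $\mathcal Q$-orthogonal complement of the constant function $f=1$.
\end{proof}

\subsection{End of the proof of Theorem \ref{T:hom}}

By uniformization and Fact F, there is a conformal diffeomorphism
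$\Psi:\Sigma\to S^2$ with $\int\Psi V\,dA=0$. Lemma \ref{L:index} gives
$$0\le\sum_i\mathcal Q(\Psi_i)=8\pi-4\pi m\lambda,$$
that is, $\alpha(\alpha+1)\le2/m$.

If $m\ge3$, this yields $d=1+1/\alpha\ge(7+\sqrt{33})/4$.

If $m=2$, then $0<\lambda\le1$. The sum of the values of $X$ on the two sheets is a
bounded solution of $\Delta_{S^2}Y+\lambda Y=0$ outside the two branch values. It
extends across them, and it vanishes because $\lambda$ is not an eigenvalue of $S^2$.
Then $X=0$ at the branch points, contradicting $0\notin\Sigma$.

If $m=1$, then $\lambda=2$ and $X$ is a linear function of $n$. So $v$ is a
nondegenerate quadratic form. \qed

\section{Rescaling. The nondegenerate case}\label{S:scale}

We return to the solution $u$ of Theorem \ref{T:main}. Now $p<2$, and so
$\alpha>1/2$.

\subsection{The choice of scales}

The functions
$$M(r)=\max_{|x|\le r}|u|,\qquad J(r)=\int_{1\le|x|\le r}\frac V{N^3}$$
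are nondecreasing. By (\ref{E:growth}), (\ref{E:p}) and Theorem \ref{T:volume}, we have
$J+\log M\le C_0\log r$ for large $r$. Let $r_k$ be a maximum point of
$J+\log M-2C_0\log r$ on $[k,\infty)$. Then
\begin{equation}\label{E:good}
M(sr_k)\le s^{2C_0}M(r_k)\quad(s\ge1),\qquad J(2r_k)-J(r_k)\le C.
\end{equation}
Define $\rho_k$ by $R(\rho_k)=r_k$, and put
$$u_k(x)=\frac{u(r_kx)}{r_k\rho_k},\qquad\e_k=\frac{r_k}{\rho_k}.$$
Then $\sigma_2(D^2u_k)=\e_k^2$. We pass to subsequences freely. In particular,
$\e_k\to\e_\infty<\infty$, and $\e_\infty>0$ is possible only if $\alpha=1$.

From now on, the symbols $y,H,\sigma,T,V,N,F,q,\eta,w,\D$ refer to $u_k$ and $\e=\e_k$.
The new function $N$ is the old one divided by $\rho_k$, and the new measure $V\,dx$ is
the old one divided by $\rho_k^3$. The results above take the following form. For
each fixed $s>0$ and all large $k$,
\begin{equation}\label{E:R1}
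\int_{N<s}V\le Cs^3,\qquad\sup_{N\le s}|x|\le Cs^\alpha,\qquad
\int_{1\le|x|\le2}\frac V{N^3}\le C.
\end{equation}
Also, $|x|\le C(1+N)^2$ everywhere. As $k\to\infty$,
\begin{gather}
\int_{N<s}\big(\D+\e^2T[\eta]\big)\to0,\qquad\sup_{N\le s}|w|\to0,\label{E:R2}\\
\int|x|^2e^{-N^2/2}V=1,\qquad\int x\,e^{-N^2/2}V\to0.\label{E:R3}
\end{gather}
The definition of $w$ shows that, for fixed $s$, the functions $u_k$ are uniformly
bounded on the sets $\{N\le s\}$.

Put $m_k=\max_{|x|\le1}|u_k|$. We may assume that either $m_k$ is bounded or
$m_k\to\infty$.

\subsection{The case of bounded $m_k$}

By (\ref{E:good}) and Fact A, the functions $u_k$ are locally uniformly Lipschitz. If
$\e_\infty>0$, then $\sup_{B(0,r_k)}|\nabla u|=O(r_k)$, and $u$ is quadratic by Fact B.

Suppose that $\e_\infty=0$. The functions $u_k$ solve the degenerate elliptic equations
\begin{equation}\label{E:Geps}
\Delta u_k-\big(|D^2u_k|^2+2\e_k^2\big)^{1/2}=0.
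\end{equation}
They converge locally uniformly to a viscosity solution $v$ of (\ref{E:deg}). Since
$w\to0$ locally uniformly, $v$ is homogeneous of degree $1+1/\alpha\in[2,3)$.

A critical point $x\ne0$ of $v$ would produce points $x_k\to x$ with
$\nabla u_k(x_k)\to0$, and hence with $N(x_k)\to0$. This contradicts the second bound in
(\ref{E:R1}). By Theorem \ref{T:hom}, $v$ is a nondegenerate quadratic form.

For this form, $T\ge0$ and $\det T=-\det D^2v\ne0$. So the equations (\ref{E:Geps}) are
smooth and uniformly elliptic near $D^2v$, uniformly in $k$. They have solutions
$v+c_k|x|^2$ with $c_k\to0$. Fact D gives $D^2u_k(0)\to D^2v\ne0$. But
$D^2u_k(0)=\e_kD^2u(0)\to0$. This contradiction completes the nondegenerate case.

\section{The degenerate case. End of the proof of Theorem \ref{T:main}}\label{S:deg}

Let $m_k\to\infty$. By (\ref{E:good}) and Fact A, the functions $u_k/m_k$ converge
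locally uniformly to a locally Lipschitz function $v$, with $v(0)=0$ and
$\max_{|x|\le1}|v|=1$. Since $|H|\le\sigma$, their gradients are bounded in $BV_{loc}$,
so they converge to $\nabla v$ in $L^1_{loc}$. As $u_k$ is bounded on $\{N\le s\}$,
\begin{equation}\label{E:zero}
v(x)=0\quad\text{whenever }x_k\to x\text{ and }\nabla u_k(x_k)\text{ is bounded.}
\end{equation}

\subsection{The limit measure}

Let $\mu$ be a weak limit of the images of $V\,dx$ under the maps $x\mapsto(x,y)$. By
(\ref{E:alg}) and (\ref{E:CS}),
$$|F-\alpha Vx|^2\le V\D,\qquad|HF-Vy|^2=|\e^2T\eta|^2\le V\e^2T[\eta].$$
Integrate $\dv(f(x,y)F)$ for $f\in C_c^\infty(\R^6)$ and use (\ref{E:R2}). In the limit,
$$\int(3f+\alpha\,x\cdot\nabla_xf+y\cdot\nabla_yf)\,d\mu=0.$$
So the dilation $(x,y)\mapsto(s^\alpha x,sy)$ multiplies the $\mu$-measure of sets by
$s^3$.

In what follows, $s$ runs through a sequence of powers of two. We write $a\approx0$ if
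$\lim_{s\to\infty}\limsup_{k\to\infty}|a|=0$. An {\bf iterated limit} is a limit taken in
this order, along subsequences.

For every compact set $A\subset\R^3\setminus\{0\}$ and every $\Lambda>0$,
\begin{equation}\label{E:small}
s^{-3}\int_{A\cap\{|y|<\Lambda s\}}V\approx0,\qquad
s^{-3}\int_{A\cap\{|y|<\Lambda s\}}T[y]\approx0.
\end{equation}
Indeed, the upper limit in $k$ of the first quantity is at most
$\mu\{x\in s^{-\alpha}A,\ |y|\le\Lambda\}$, which tends to $0$. For the second, let $t_j$
be the limit in $k$ of the integral of $T[y]/|y|^3$ over
$A\cap\{2^j\le|y|<2^{j+1}\}$. By (\ref{E:per}), $\sum t_j<\infty$. Hence
$s^{-3}\sum_{2^j\le\Lambda s}8^jt_j\to0$.

\subsection{Finding a plane}

Let $e_{k,s}$ be the measure $s^{-1}\sigma\,{\bf 1}_{|y|<s}\,dx$, and let $e$ be an
iterated weak limit of these measures. By (\ref{E:per}), $e(B(x,r))\le Cr^2$.

\begin{Lemma}\label{L:nonzero}
$e\ne0$.
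\end{Lemma}

\begin{proof}
Suppose $e=0$, and let $\chi=\min(|y|/s,1)$. Since $|\nabla\chi|\,dx\le e_{k,s}$, we have
$\int|\nabla\chi|\approx0$ over each ball. As $k\to\infty$, $\chi\to1$ locally in measure on
the set $\{\nabla v\neq0\}$, which has positive measure. The Poincar\'e inequality gives
$\int(1-\chi)\approx0$ over each ball. Consequently, for each fixed $s$ the measure of
$\{|y|<s\}$ in any ball tends to $0$.

Thus $n_{s'}-n_s\to0$ in $L^1_{loc}$ for fixed $s'<s$. By (\ref{E:divn}), for smooth
compactly supported $\varphi\ge0$,
$$\limsup_k\int\varphi\,de_{k,s'}\le\limsup_k\int\varphi\,de_{k,s}.$$
Let $s\to\infty$. We get $\int_{N<s'}\sigma\to0$, and hence $\int_{N<s'}q\to0$, for every
$s'$. But $\alpha^2V|x|^2\le2q+2\D$. This contradicts (\ref{E:R2}) and (\ref{E:R3}).
\end{proof}

\begin{Lemma}\label{L:plane}
The function $v$ vanishes on a plane.
\end{Lemma}

\begin{proof}
Let $\hat e$ be an iterated weak limit of the images of $s^{-1}\sigma\,dx$ under the maps
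$x\mapsto(x,\zeta)=(x,y/s)$. By (\ref{E:per}), $\hat e\{|x|<r,\ |\zeta|<t\}\le Cr^2t$. So
$\hat e$ charges neither $\{x=0\}$ nor $\{\zeta=0\}$. By Lemma \ref{L:nonzero},
$\hat e\ne0$. By (\ref{E:zero}), $v(x)=0$ on the support of $\hat e$.

For $f,g\in C_c^\infty(\R^3\setminus\{0\})$, the identity $\dv T=0$ gives
$$s^{-1}\int g(y/s)\,T\nabla f=-s^{-2}\int f\,TH\,(\nabla g)(y/s).$$
Since $|TH|^2\le C\sigma V$, the right hand side is $\approx0$, by (\ref{E:per}) and
(\ref{E:small}). On the left we may replace $T$ by $\sigma(I-n\otimes n)$, where $n=y/|y|$.
The error is $\approx0$ by (\ref{E:rank}), (\ref{E:per}) and (\ref{E:small}). Therefore
$$\int g(\zeta)\Big(I-\frac{\zeta\otimes\zeta}{|\zeta|^2}\Big)\nabla f(x)\,d\hat e=0.$$
The bound $Cr^2t$ allows us to remove the restriction that $f$ vanishes near $0$.

Now disintegrate $\hat e$ with respect to $\zeta$. For almost every $\zeta$, the conditional
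measure is invariant under translations orthogonal to $\zeta$. So the $x$-projection of
the support of $\hat e$ contains a plane.
\end{proof}

After a rotation, this plane is $\{x_3=c\}$. We write $x=(x',x_3)$ and $y=(y',y_3)$.

\begin{Lemma}\label{L:one}
The function $v$ depends only on $x_3$.
\end{Lemma}

\begin{proof}
On a minimal surface in $\R^3$ with unit normal $\nu$, the Laplacian of $u_k$ is
$T[\nu]\ge0$. So $v$ is subharmonic on every minimal surface.

Let $t>c$ and $0<a<1$. Consider the piece of a catenoid
$$x_3=t-a\big(\arcosh(|x'|/a)-\arcosh(1/a)\big),\qquad|x'|\ge1,\quad x_3\ge c.$$
It is bounded by the unit circle at height $t$ and by a circle on which $v=0$. Hence
$v$ is bounded above on it, independently of $a$. As $a\to0$, these pieces converge
locally to $\{x_3=t,\ |x'|\ge1\}$. Thus $v$ is subharmonic and bounded above on the plane
$\{x_3=t\}$, so it is constant there. The case $t<c$ is the same.
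\end{proof}

The $x$-projection of the support of $\mu$ is a cone, and $v=0$ on it by (\ref{E:zero}).
Since $v\not\equiv0$, this cone misses some plane $\{x_3=t\}$ with $t\ne0$. So $x_3$ does
not change sign on it. By (\ref{E:R3}), $\int x_3e^{-(\e_\infty^2|x|^2+|y|^2)/2}d\mu=0$.
Therefore $x_3=0$ on the support of $\mu$.

The function $x_3$ is harmonic on $\Gamma$. The mean value and Caccioppoli inequalities
give $\sup_{N\le s}|x_3|\to0$ and $\int_{N<s}T_{33}\to0$ for each fixed $s$. Together with
(\ref{E:rank}), this yields
\begin{equation}\label{E:flat}
\sup_{N\le s}|x_3|\to0,\qquad\int_{N<s}|H-\sigma\,\mathbf e_3\otimes\mathbf e_3|\to0.
\end{equation}
The second relation in (\ref{E:small}) now becomes
\begin{equation}\label{E:vert}
s^{-3}\int_{A\cap\{|y|<\Lambda s\}}\sigma|y'|^2\approx0.
\end{equation}

\subsection{The density of the plane}

\begin{Lemma}\label{L:two}
For every $\delta\in(0,1/2)$ and every closed annulus $A'\subset\R^2\setminus\{0\}$ centered
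at $0$, the iterated limit of $e_{k,(1+\delta)s}(A'\times[-1,1])$ is at least
$2|A'|/(1+\delta)$.
\end{Lemma}

\begin{proof}
Let $a$ be a smooth function on $\R^2$ with $0\le a\le1$, supported in the open unit disc
and equal to $1$ on the disc of radius $1/2$. Let $b(t)=\frac12\max(-1,\min(t,1))$. Put
$$\kappa(x')=\int_{-1}^1a(y'/s)\,\partial_3\big(b(y_3/s)\big)\,dx_3.$$
By (\ref{E:flat}), for fixed $s$ and large $k$ we have $|y|>4s$ at both ends of the segments
$\{x'\}\times[-1,1]$, $x'\in A'$. We record three properties of $\kappa$.

First, (\ref{E:flat}) and (\ref{E:vert}) give, up to errors $\approx0$,
\begin{equation}\label{E:kappa}
e_{k,s}(A'\times[-1,1])\le2\int_{A'}\kappa\le(1+\delta)\,e_{k,(1+\delta)s}(A'\times[-1,1]).
\end{equation}

Second, an integration by parts in $x_3$ gives
$\partial_i\kappa=\int(\partial_ia\,\partial_3b-\partial_3a\,\partial_ib)\,dx_3$, where $a$ and $b$
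stand for the composite functions. The integrand is at most $Cs^{-2}|\cof H|$, and it
vanishes for $|y|>2s$. Since $|\cof H|\le C(\e^2+\sqrt{\sigma V})$, we conclude from
(\ref{E:per}) and (\ref{E:small}) that $\int_{A'}|\nabla\kappa|\approx0$.

Third, suppose that the segment over $x'$ misses the set
$\{s/2\le|y'|\le s,\ |y_3|\le s\}$. Then $a$ is identically $0$ or $1$ on each interval where
$|y_3|<s$. Each such interval contributes $0$ or $\pm1$, so $\kappa(x')$ is an integer. If the
segment meets that set, then $y$ travels a distance at least $s/4$ inside
$\{|y'|\ge s/4,\ |y|<2s\}$. Since $|H|\le\sigma$, the integral of
$s^{-3}\sigma|y'|^2\,{\bf 1}_{|y|<2s}$ over the segment is then at least $1/64$. By
(\ref{E:vert}), the measure of the set of such $x'\in A'$ is $\approx0$.

By the Poincar\'e inequality, $\kappa$ has a constant iterated limit in
$L^1_{loc}(\R^2\setminus\{0\})$, and this constant is an integer. The measure $e$ is nonzero,
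is supported in $\{x_3=0\}$ and has no atoms. So the constant is at least $1$, by the first
inequality in (\ref{E:kappa}). The second inequality completes the proof.
\end{proof}

Next we show that the plane exhausts the right hand side of the perimeter inequality.

\begin{Lemma}\label{L:lens}
$\displaystyle\int_{|x|\le2,\ |y|\ge2s}\frac{T[y]}{|y|^3}\approx0$.
\end{Lemma}

\begin{proof}
For $l>2$ let $h(x')=2$ if $|x'|\le2$, and $h(x')=2\log(l/|x'|)/\log(l/2)$ if $2\le|x'|\le l$.
The set $\{|x'|<l,\ |x_3|<h(x')+\delta\}$ contains the ball $\{|x|\le2\}$. Its perimeter is at
most
$$2\pi l^2+\int|\nabla h|^2+4\pi l\delta=2\pi l^2+\frac{8\pi}{\log(l/2)}+4\pi l\delta.$$
By approximation, (\ref{E:per}) applies to the indicator function of this set. Use it at the
level $(1+\delta)s$. By Lemma \ref{L:two} and (\ref{E:flat}), the iterated limit of the first
term in (\ref{E:per}) is at least $2\pi l^2/(1+\delta)$. The second term dominates the integral
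in the statement. It remains to let $\delta\to0$ and then $l\to\infty$.
\end{proof}

\subsection{The flux}

Let $\varphi(r)$ be smooth and nonincreasing, equal to $1$ for $r\le1$ and to $0$ for $r\ge2$.
Put $f(x)=-\varphi'(|x|)/|x|\ge0$, where the prime now denotes $d/dr$. In the rescaled
variables, (\ref{E:flux}) reads
$$4\pi\Theta=\lim_{k\to\infty}\int f\,\frac{x\cdot F}{N^3}.$$

The part of the integral where $|y|\ge2s$ is at most
$$C\Big(\int_{1\le|x|\le2}\frac V{N^3}\Big)^{1/2}
\Big(\int_{|x|\le2,\ |y|\ge2s}\frac{T[y]+\sigma}{|y|^3}\Big)^{1/2}.$$
The first factor is bounded by (\ref{E:R1}). The term $\sigma/|y|^3$ contributes $O(s^{-2})$ to the
second integral, by (\ref{E:per}) and dyadic summation. So this part is $\approx0$, by Lemma
\ref{L:lens}.

In the remaining part, $N$ is bounded, and it is bounded away from $0$ by (\ref{E:R1}). We have
$|\alpha\,x\cdot F-q|^2\le q\D$. So, by (\ref{E:R2}), we may replace $\alpha\,x\cdot F$ by $q$. Put
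$c_*=1$ if $\e_\infty=0$, and $c_*=4/3$ otherwise. Since $T\le\frac43\sigma I$,
$$q\le c_*\big(\e^2\sigma|x|^2+T[y]\big),$$
up to a term whose integral tends to $0$ as $k\to\infty$. On the other hand,
$$\frac{\e^2\sigma|x|^2+T[y]}{N^3}=\dv\frac yN+\frac{\e^2\,x\cdot y}{N^3}.$$

Let $\chi(x_3)$ be the piecewise linear function equal to $1$ for $|x_3|\le\delta$ and to $0$ for
$|x_3|\ge2\delta$. By (\ref{E:flat}), for large $k$ we have $\chi=1$ on the region
$\{|x|\le2,\ |y|<2s\}$. Since $|y/N|\le1$,
$$4\pi\alpha\Theta\le c_*\int|\nabla(f\chi)|+C\delta
\le2c_*\int_{\R^2}f(x',0)\,dx'+C\delta=4\pi c_*+C\delta.$$
Thus $\alpha\Theta\le c_*$. Recall that $\alpha=1$ if $\e_\infty>0$. We obtain
\begin{equation}\label{E:Theta}
\Theta\le\max(1/\alpha,\,4/3)<2.
\end{equation}

\subsection{Conclusion}

By Fact C, $\rho_k^{-1}\Gamma$ converges to a special Lagrangian cone of density $\Theta$. By
(\ref{E:flat}), this cone lies in the hyperplane $\{x_3=0\}\subset\R^6$. Every Lagrangian plane in
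that hyperplane contains the direction of the $y_3$-axis. So the cone is the product of this axis
with a two-dimensional area minimizing cone. By Fact C, $\Theta$ is an integer.

Now (\ref{E:Theta}) gives $\Theta=1$. Hence $\Gamma$ is a plane and $u$ is a quadratic polynomial.
Together with Section \ref{S:scale}, this proves Theorem \ref{T:main}. \qed

\section{Concluding remarks}\label{S:concl}

\begin{itemize}
\item We have not shown that the exponent $3$ in Theorem \ref{T:main} is optimal, and the case
$\gamma=3$ is not covered.
\item For $3\le\gamma<(7+\sqrt{33})/4$, the nondegenerate case is unchanged. In the degenerate case,
$\Theta$ is still an integer not exceeding $\gamma-1$. So a non-quadratic solution with such growth
would have a gradient graph of density exactly $2$ at infinity. Excluding that density would extend
Theorem \ref{T:main} to this range.
\end{itemize}

\end{document}
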